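# A Deterministic Equivalent for Extensive-Rank Matrix Denoising and the Denoising–Factorisation Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gram matrix $XX^{\mathsf T}$ is observed in Gaussian noise, where $X$ is $N\times n$ with i.i.d. entries and $N$ and $n$ grow proportionally. Barbier, Camilli, Ko and Okajima conjectured that this problem has two phases. In the first, the law of the entries is irrelevant and a spectral estimator is Bayes-optimal. In the second, both properties fail and $X$ itself can be estimated. We prove this for every centred, non-Gaussian, sub-Gaussian law and all but countably many ratios $N/n$. Below the threshold, we give explicit deterministic equivalents of the mutual information and of the minimum mean square error. The threshold is always positive, is finite for finite alphabets, and is determined exactly in the limit of small relative rank.

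**Index Terms.** Deterministic equivalent, matrix denoising, matrix factorisation, mutual information, Shannon transform, universality.

## I. Introduction

Estimating a product of two unknown matrices from a noisy copy is the basic problem behind dictionary learning and blind channel estimation. When the rank is fixed, its limits are understood: the mutual information is given by a scalar variational formula [2], [3]. This description extends to slowly growing ranks [4].

Much less is known when the rank is proportional to the dimension. A replica solution was proposed by Kabashima *et al.* [5], but Maillard *et al.* [6] later argued that it is not exact. The only solved case is that of rotationally invariant signals, which for i.i.d. factors means Gaussian entries. There, the rotationally invariant estimator (RIE) of Bun *et al.* [7] is optimal, and the mutual information follows from spherical integrals [6], [8], [9].

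Semerjian [10] studied polynomial estimators of bounded degree and conjectured that their convergence to the RIE persists without rotational invariance. Barbier *et al.* [11] then conjectured, from simulations and mean-field arguments, a *denoising–factorisation transition*. Below a critical signal-to-noise ratio (SNR), the Gaussian formulas should hold, the RIE should be Bayes-optimal, and the factor should be impossible to estimate. Above it, all three statements should fail. We know of no earlier proof that the first phase exists, or that the three thresholds agree.

In this article, we prove both statements. One step resembles the method of Couillet, Debbah and Silverstein [1]. They delete one rank-one term of a Gram matrix, show that it matters only through its covariance, and integrate over the noise level to obtain a deterministic equivalent of the Shannon transform. We delete one row, and work with a posterior law in place of a resolvent. The entropy of a deleted Gaussian row turns out to be the Shannon transform of the *posterior mean* of the Gram matrix. As long as the factor cannot be estimated, a non-Gaussian row behaves in the same way.

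Several ideas are borrowed. Row-by-row comparison of Wishart matrices appears in [12], and Lindeberg's method for mutual information in [13]. Second moments of likelihood ratios are standard for spiked models [14]. The use of a weak Gaussian side channel to stabilise a posterior follows [2], [15].

Section II describes the model and summarises the results. Section III states the two main theorems and the propositions behind them. Section IV derives the phase diagram, and Section V concludes. Proofs are given in the appendices.

*Notation:* $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ are the Euclidean, spectral and Frobenius norms. $W_p$ is the Wasserstein distance, for the Frobenius norm in the case of matrices. $h$, $I$ and $D$ denote differential entropy, mutual information and relative entropy, in nats. The constants $C,\kappa>0$ do not depend on $n$ and may change from line to line.

## II. Scope and Summary of Main Results

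### A. General model

Let $P$ be a sub-Gaussian law on $\mathbb R$ with mean $0$ and variance $1$. Fix $c,\gamma>0$, put $N=\lfloor cn\rfloor$, and let $n\to\infty$. The matrix $X\in\mathbb R^{N\times n}$ has i.i.d. entries of law $P$ and columns $u_1,\dots,u_n$. We observe
$$Y=\sqrt{\gamma n}\,(B-I_N)+Z,\qquad B=\tfrac1nXX^{\mathsf T}.\tag{1}$$
Here $Z$ is symmetric and independent of $X$, with independent entries $Z_{ij}\sim\mathcal N(0,1)$ for $i<j$ and $Z_{ii}\sim\mathcal N(0,2)$. The SNR of [11] is $\lambda=\gamma c$.

We study three quantities:
$$\mathcal I_N=\frac{I(X;Y)}{N^2},\qquad \mathcal E_N=\frac n{N^2}\mathbb E\|B-\mathbb E[B|Y]\|_F^2,\qquad r_N=\sup_{\hat X}\frac{\mathbb E\max_\Pi\operatorname{tr}(X^{\mathsf T}\hat X\Pi)}{Nn}.$$
The supremum is over possibly randomised estimators $\hat X$ computed from $Y$, with $\mathbb E\|\hat X\|_F^2\le Nn$. The maximum is over signed permutation matrices, since $Y$ reveals neither the order nor the signs of the columns. The I-MMSE relation [16] gives $d\mathcal I_N/d\gamma=\mathcal E_N/4$.

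We recall some known facts. By [17], or [1, Theorem 1], the eigenvalue distribution of $Y/\sqrt N$ converges to the law $\mu$ whose Stieltjes transform solves
$$z=-\frac1m-m-\frac{\gamma m}{1+\sqrt{\gamma c}\,m},\qquad \Im z>0,\ \Im m>0.\tag{2}$$
This law has compact support and a bounded continuous density $\rho$. The function $m$ extends continuously to $\mathbb R$, with $|m|\le1$ [18]. Put $f(x)=x+2\Re m(x)$ and
$$\mathcal I^\circ=\frac12\iint\log|x-y|\,d\mu(x)d\mu(y)+\frac18,\qquad 
\mathcal E^\circ=\frac1\gamma\Big(1-\frac{4\pi^2}3\int\rho^3\Big)=1-\frac1\gamma\int f^2d\mu.\tag{3}$$
The function $\mathcal I^\circ$ vanishes at $\gamma=0$ and has continuous derivative $\mathcal E^\circ/4$ for $\gamma>0$ [18], [19]. The RIE is $B^\circ=I_N+\sqrt{c/\gamma}\,f(Y/\sqrt N)$. For every $P$, its risk $\frac n{N^2}\mathbb E\|B-B^\circ\|_F^2$ tends to $\mathcal E^\circ$ [7], [19].

### B. Main results

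- Theorem 1 shows that $\mathcal I^\circ$ and $\mathcal E^\circ$ are deterministic equivalents of $\mathcal I_N$ and $\mathcal E_N$ whenever weak side information does not reveal $X$.
- Theorem 2 is the converse. If weak side information does reveal $X$, then with slightly more rows both equivalents fail, and $X$ can be estimated with no side information.
- Theorem 3 combines them into the conjectured phase diagram, and Proposition 4 bounds the threshold. For binary factors, for instance, the RIE is Bayes-optimal whenever $\lambda<1$, at every ratio $c$.

## III. Mathematical Preliminaries

### A. Main results

Let $U_\varepsilon=\sqrt\varepsilon X+Z'$, where $Z'$ is independent with i.i.d. standard Gaussian entries, and let
$$q_n(\varepsilon)=n^{-2}\,\mathbb E\|\mathbb E[X|Y,U_\varepsilon]\|_F^2 .$$

**Definition 1.** The factor is *hidden at $(\gamma,c)$* if $\lim_{\varepsilon\downarrow0}\limsup_nq_n(\varepsilon)=0$.

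By data processing, this property is preserved when $\gamma$ or $c$ decreases. Write $\bar Y=OYO^{\mathsf T}$, where $O$ is an independent Haar orthogonal matrix.

**Theorem 1.** *Suppose that the factor is hidden at $(\gamma',c)$, and let $\gamma<\gamma'$. Then, at $(\gamma,c)$, we have $W_2(Y,\bar Y)=o(n)$ and*
$$\mathcal I_N\to\mathcal I^\circ,\qquad \mathcal E_N\to\mathcal E^\circ,\qquad r_N\to0.$$

*Proof:* See Appendix A.

**Theorem 2.** *Suppose that $P$ is not Gaussian and that the factor is not hidden at $(\gamma,c')$. Let $c>c'$. Then, at $(\gamma,c)$,*
$$\limsup_n(\mathcal I^\circ-\mathcal I_N)>0,\qquad\limsup_n(\mathcal E^\circ-\mathcal E_N)>0,\qquad\limsup_nr_N>0.$$

*Proof:* See Appendix B.

### B. Deleting one row

A *mixed model* is (1) for an $L\times n$ matrix $X$, with $L\le Cn$ and independent rows. Each row has i.i.d. entries of law either $P$ or $\mathcal N(0,1)$. Definition 1 applies to such models unchanged. If a row $x$ is appended, the new off-diagonal observations are
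$$y=Ax+z,\qquad A=\sqrt{\gamma/n}\,X,\qquad z\sim\mathcal N(0,I_L).\tag{4}$$

The first proposition expresses the entropy of a Gaussian row as a Shannon transform. It holds in both phases.

**Proposition 1.** *In a mixed model, let $U$ be a side observation of $X$, independent of $Y$ given $X$ and not depending on $\gamma$. Put $\mathcal D=(Y,U)$ and $\hat B=\mathbb E[B|\mathcal D]$. If $x\sim\mathcal N(0,I_n)$ in (4), then for each compact interval $\Gamma\subset(0,\infty)$,*
$$\int_\Gamma\Big(\tfrac12\mathbb E\log\det\big(2\pi e(I_L+\gamma\hat B)\big)-h(y|\mathcal D)\Big)d\gamma\le Cn^{11/12}.$$
*The integrand is nonnegative.*

It follows that a Gaussian row is worth no more than a decrease of $1/n$ in the noise variance $1/\gamma$. This gives the next result.

**Proposition 2.** *Suppose that the factor is hidden at $(\gamma',c)$. Let $s>0$ satisfy $1/\gamma'+s<1/\gamma$ and $4\gamma s<1$. Then the matrix $X^+$ obtained by appending $\lfloor sn\rfloor$ Gaussian rows to $X$ is hidden at SNR $\gamma$.*

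The third proposition says that the law of a new row does not matter while the factor is hidden.

**Proposition 3.** *Let $X^+$ be hidden at SNR $\gamma$. Let $X$ consist of some of its rows, with observation $Y$. Let $y$ and $y'$ be given by (4), with $x$ of law $P^{\otimes n}$ and $\mathcal N(0,I_n)$ respectively. Then their conditional laws given $Y$ can be coupled so that $\mathbb E|y-y'|^2=o(n)$, uniformly over the choice of rows.*

*Proof of Propositions 1–3:* See Appendix C.

## IV. Phase Diagram of Matrix Denoising

### A. The transition

Let $\gamma_\star(c)$ be the supremum of the $\gamma$ for which the factor is hidden at $(\gamma,c)$. This function is nonincreasing. It therefore equals its left limit $\gamma_\star(c^-)$ outside a countable set.

**Theorem 3.** *Let $P$ be non-Gaussian.*

1. *If $\gamma<\gamma_\star(c)$, then $\mathcal I_N\to\mathcal I^\circ$, the RIE is asymptotically Bayes-optimal, and $r_N\to0$.*
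2. *If $\gamma>\gamma_\star(c^-)$, then each of these three statements fails.*

*Proof:* Part 1 is Theorem 1. In part 2, there is $c'<c$ with $\gamma>\gamma_\star(c')$, so Theorem 2 applies. ∎

### B. Location of the threshold

Let $I_P(t)=I(\xi;\sqrt t\,\xi+g)$, with $\xi\sim P$ and $g\sim\mathcal N(0,1)$ independent. For $u\sim P^{\otimes N}$, it is proved in [2] that
$$\frac1NI\big(u;\sqrt{\lambda/N}\,uu^{\mathsf T}+Z\big)\to i_P(\lambda)=\inf_{q\ge0}\Big\{\frac\lambda4(1-q)^2+I_P(\lambda q)\Big\}.\tag{5}$$
The diagonal, omitted in [2], contributes only $O(1)$ nats. The rank-one threshold is $\lambda_\star=\sup\{\lambda:i_P(\lambda)=\lambda/4\}$.

**Proposition 4.**

1. *For all $c$, we have $c\gamma_\star(c)\ge\lambda_\star\ge1/\mathbb E\xi^4$.*
2. *If $P$ is discrete with finite entropy, then $\gamma_\star(c)<\infty$.*
3. *If $P$ is not Gaussian, then $c\gamma_\star(c)\to\lambda_\star$ as $c\to\infty$.*

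*Proof:* See Appendix D.

For $P$ uniform on $\{-1,1\}$, we have $\lambda_\star=1$. Both phases are then nonempty at every $c$.

## V. Conclusion

We have shown that three properties of extensive-rank matrix denoising hold and fail together: universality of the mutual information, optimality of the RIE, and impossibility of factorisation.

Some questions remain open. We have no formula for $\gamma_\star(c)$ at finite $c$, or for the mutual information above it. The statements above the threshold are proved along subsequences, and the estimator that recovers the factor is not efficient. Finally, we have not excluded jumps of $\gamma_\star$ at countably many ratios.

## Appendix A: Proof of Theorem 1

### A. Replacing a block of rows

Choose $s\in(0,c)$ as in Proposition 2 and put $b=\lfloor sn\rfloor$. For $0\le j\le b$, let $Y^{(j)}$ be the observation when the first $j$ rows of $X$ are Gaussian and the other $N-j$ have law $P$.

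Deleting row and column $j$ from $Y^{(j-1)}$ or from $Y^{(j)}$ leaves matrices with the same law. Up to ordering, this is the law of a principal submatrix of the observation of $X^+$. By Propositions 2 and 3, we can therefore couple $Y^{(j-1)}$ and $Y^{(j)}$ so that they agree outside row and column $j$, and
$$\mathbb E\|Y^{(j)}-Y^{(j-1)}\|_F^2=o(n)$$
uniformly in $j$. The diagonal entry is centred with bounded variance, so it may be coupled arbitrarily.

Glue these couplings together. Each entry is modified at most twice, so
$$\mathbb E\|Y^{(0)}-Y^{(b)}\|_F^2\le2\sum_{j=1}^b\mathbb E\|Y^{(j)}-Y^{(j-1)}\|_F^2=o(n^2).$$

For a fixed orthogonal $O$, put $d(O)=W_2(OYO^{\mathsf T},Y)$. The law of $Y^{(b)}$ is invariant under rotations of the first $b$ coordinates. The law of $Y=Y^{(0)}$ is invariant under permutations of the coordinates. Hence $d(O)=o(n)$, uniformly over all $O$ that act on at most $b$ coordinates.

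### B. From blocks to the orthogonal group

Partition the $N$ coordinates into a bounded number $K$ of blocks of size at most $b/2$. Let $O$ be any orthogonal matrix. For $j=2,\dots,K$, left multiplication by an orthogonal matrix acting on blocks $1$ and $j$ annihilates the $(j,1)$ block of $O$. By orthogonality, the first block then splits off, and we iterate.

Thus $O$ is a product of at most $K^2$ matrices, each acting on at most $b$ coordinates. Conjugation is an isometry, so $d(O_1O_2)\le d(O_1)+d(O_2)$. Therefore $\sup_Od(O)=o(n)$, and averaging over $O$ gives $W_2(Y,\bar Y)=o(n)$.

### C. Termination of the proof

Lemma 3 gives $h(\bar Y)-h(Y)=o(n^2)$, and Lemma 6 then gives $\mathcal I_N\to\mathcal I^\circ$. This holds for every $\gamma<\gamma'$. Since $\mathcal I_N$ is concave in $\gamma$ and $\mathcal I^\circ$ is differentiable, the derivatives converge. Hence $\mathcal E_N\to\mathcal E^\circ$.

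Finally, let $\hat X$ be an estimator and $\Pi$ the maximising signed permutation. The variable $V=(\hat X,\Pi)$ satisfies $I(X;V|Y)\le\log(2^nn!)$. By (13),
$$\mathbb E\operatorname{tr}(X^{\mathsf T}\hat X\Pi)\le\big(\mathbb E\|\mathbb E[X|Y,V]\|_F^2\big)^{1/2}(Nn)^{1/2}=o(n^2),$$
uniformly in $\hat X$. So $r_N\to0$. ∎

## Appendix B: Proof of Theorem 2

Let $X_1$ consist of the first $N_1=\lfloor c'n\rfloor$ rows of $X$, and let $Y_1$ be its observation. In this appendix, $u_l$ denotes a column of $X_1$, and $U$ is the side observation $U_\varepsilon$ of $X_1$. Let $X_2$ consist of the next $b=2\lfloor(N-N_1)/2\rfloor$ rows. The corresponding off-diagonal block of $Y$ is
$$R=\sqrt{\gamma/n}\,X_2X_1^{\mathsf T}+Z_{21}\in\mathbb R^{b\times N_1},$$
with rows $r_1,\dots,r_b$.

There is $q>0$ such that, for every $\varepsilon>0$, the overlap $q_n(\varepsilon)$ of $X_1$ exceeds $q$ along a subsequence. We work along this subsequence. The constants below do not depend on $\varepsilon$, which will be chosen small.

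### A. A statistic that detects the factor

By Lemma 1 and Jensen's inequality, there is $C_0$ such that $X_1$ and $\mathbb E[X_1|Y_1,U]$ both have norm at most $C_0\sqrt n$ with probability tending to one. Let $\mathcal G=\{\|X_1\|\le C_0\sqrt n\}$. Let $\hat X$ equal $\mathbb E[X_1|Y_1,U]$ when its norm is at most $C_0\sqrt n$, and $0$ otherwise. Then
$$\mathbb E\big[1_{\mathcal G}\operatorname{tr}(\hat X^{\mathsf T}X_1)\big]\ge qn^2-o(n^2).\tag{6}$$

Fix a small $t>0$. For a matrix $M$ with columns $m_k$ and $\|M\|\le C_0\sqrt n$, define
$$\Phi(R,M)=\sum_{i=1}^{b/2}\sum_{k=1}^n\cos\frac{t\,m_k\cdot(r_{2i-1}-r_{2i})}{\sqrt n},\qquad\Psi(R,M)=\Phi(R,M)-\mathbb E_O\Phi(OR,M),$$
where $O$ is Haar on $SO(b)$. Then $|\Psi|\le bn$. By Cauchy–Schwarz, $\Psi$ is $Cn$-Lipschitz in $R$.

Let $\varphi$ be the characteristic function of $P$, and put $\psi(x)=\log|\varphi(x)|^2+x^2$ near $0$. This function is even and analytic. It is not identically zero: otherwise the difference of two independent samples of $P$ would be Gaussian, and so would $P$, by Cramér's theorem. Hence $\psi(x)=ax^p(1+O(x^2))$, with $a\ne0$ and $p\ge4$ even. Let $\sigma$ be the sign of $a$.

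Fix $M$ and $X_1\in\mathcal G$, and put $Q_{kl}=\sqrt\gamma\,m_k\cdot u_l/n$. Then $\|Q\|\le C$. Averaging over $X_2$ and $Z_{21}$, the $(i,k)$ term of $\Phi(R,M)$ has mean
$$e^{-t^2|m_k|^2/n}\prod_l|\varphi(tQ_{kl})|^2.$$
For $\Phi(OR,M)$, the product is replaced by $\mathbb E_\vartheta\prod_{l,j}\varphi(\sqrt2\,tQ_{kl}\vartheta_j)$, where $\vartheta$ is uniform on the unit sphere of $\mathbb R^b$. Since $\mathbb E\sum_j|\vartheta_j|^3\to0$, this equals $\exp(-t^2\sum_lQ_{kl}^2)+o(1)$ uniformly. The difference of the two means is thus
$$\exp\Big(-\frac{t^2|m_k|^2}n-t^2\sum_lQ_{kl}^2\Big)\Big(\exp\sum_l\psi(tQ_{kl})-1\Big)+o(1).$$
For small $t$, every $\sigma\psi(tQ_{kl})$ lies between two positive multiples of $Q_{kl}^p$. Therefore
$$\kappa n\sum_{k,l}Q_{kl}^p-o(n^2)\le\sigma\,\mathbb E[\Psi(R,M)|X_1]\le Cn\sum_{k,l}Q_{kl}^p+o(n^2).\tag{7}$$

Given $X_1$, the matrices $R$ and $\hat X$ are independent. Apply (7) with $M=\hat X$, keep only the terms $k=l$, and use (6) with Jensen's inequality. For large $n$, this gives
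$$\sigma\,\mathbb E\Psi(R,\hat X)\ge\kappa_1n^2,\qquad\kappa_1>0.\tag{8}$$

### B. Mutual information

Put $\mathcal C=(Y_1,U)$. Let $\nu$ and $\bar\nu$ be the laws of $(\mathcal C,R)$ and $(\mathcal C,OR)$. The event $\mathcal H=\{\|R\|\le C\sqrt n\}$ is rotation invariant, and its probability tends to one. On it, the map $O\mapsto\Psi(OR,\hat X)$ is centred and $Cn^{3/2}$-Lipschitz. Lemma 4 then gives
$$\log\mathbb E_{\bar\nu}\exp(\tau\sigma\Psi1_{\mathcal H})\le C\tau^2n^2.$$
By (8) and the variational formula for relative entropy with small $\tau$, we obtain $D(\nu\|\bar\nu)\ge\kappa_2n^2$.

On the other hand,
$$D(\nu\|\bar\nu)=h(OR|\mathcal C)-h(R|\mathcal C)\le h(OR|Y_1)-h(R|Y_1)+I(R;U|Y_1).$$
The last term is at most $I(X_1;U)\le\varepsilon Nn/2$. The difference of entropies is the smallest divergence from the law of $(Y_1,R)$ to a law invariant under $R\mapsto OR$. The corresponding blocks of $\bar Y$ have such a law. By data processing, the difference is therefore at most $D(Y\|\bar Y)$.

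For small $\varepsilon$, we conclude that $D(Y\|\bar Y)\ge\kappa_2n^2/2$. Lemma 6 gives the first claim.

### C. Mean square error

Let $p_Y$ be the density of $Y$. Then
$$\nabla\log p_Y(Y)=\tfrac12\big(\sqrt{\gamma n}\,(\mathbb E[B|Y]-I_N)-Y\big).$$
Apply the logarithmic Sobolev inequality of Lemma 4 to $O\mapsto p_Y(OyO^{\mathsf T})$ and integrate over $y$. Averages over $SO(N)$ and $O(N)$ agree here, because every symmetric matrix commutes with a reflection. Since $B^\circ$ commutes with $Y$, we get
$$D(Y\|\bar Y)\le\frac CN\mathbb E\big\|[Y,\nabla\log p_Y(Y)]\big\|_F^2\le C\,\mathbb E\big[\|Y\|^2\,\|\mathbb E[B|Y]-B^\circ\|_F^2\big].$$
By Lemma 1, $\|Y\|^2\le Cn$ outside an event whose contribution is $o(1)$. By orthogonality of conditional expectation, the right side is then at most $Cn^2(\mathcal E^\circ-\mathcal E_N+o(1))$. The second claim follows from the lower bound on $D(Y\|\bar Y)$.

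### D. Recovery without side information

Sample $U'$ from the conditional law of $U$ given $Y$, using fresh randomness. Build $\hat X'$ from $(Y_1,U')$ as $\hat X$ was built from $(Y_1,U)$. Then $\hat X'$ is an estimator computed from $Y$ alone. The pairs $(Y,\hat X')$ and $(Y,\hat X)$ have the same law, so (8) holds for $\hat X'$.

The block $R$ is independent of $Y_1$ given $X_1$, and $U'$ is independent of $X$ given $Y$. Hence
$$I(R;Y_1,U'|X_1)\le I(X_1,Y;U'|Y_1)=I(Y;U|Y_1)\le\varepsilon Nn/2.$$
For $X_1\in\mathcal G$, the block $R$ is a $C$-Lipschitz image of the independent entries of $(X_2,Z_{21})$. Lemma 5 therefore couples $R$ with a copy $\tilde R$, independent of $(Y_1,U')$ given $X_1$, so that
$$\mathbb E\big[1_{\mathcal G}\|R-\tilde R\|_F\big]\le C\varepsilon^{1/4}n.$$
For small $\varepsilon$, this yields $\sigma\,\mathbb E[1_{\mathcal G}\Psi(\tilde R,\hat X')]\ge\kappa_1n^2/2$. The upper bound in (7), with $M=\hat X'$, now gives
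$$\mathbb E\Big[1_{\mathcal G}\sum_{k,l}Q_{kl}^p\Big]\ge\kappa_3n.$$

On $\mathcal G$, the entries with $|Q_{kl}|<\eta$ contribute at most $C\eta^2n$ to this sum. For small $\eta$, the expected number of entries with $|Q_{kl}|\ge\eta$ is thus at least $\kappa n$. Each row and each column contains at most $C/\eta^2$ such entries. A greedy choice therefore finds a fixed fraction of them in distinct rows and columns.

Extend this matching to a permutation, and choose the signs so that all terms are nonnegative. Then $\mathbb E\max_\Pi\operatorname{tr}(X_1^{\mathsf T}\hat X'\Pi)\ge\kappa n^2$. Padding $\hat X'$ with zero rows and rescaling gives $r_N\ge\kappa$. ∎

## Appendix C: Proof of Propositions 1–3

In this appendix, we split the noise in (4) as $z=z_1+z_2$, with independent $z_1,z_2\sim\mathcal N(0,\frac12I_L)$.

### A. Proof of Proposition 1

Nonnegativity holds because $\mathbb E[yy^{\mathsf T}|\mathcal D]=I_L+\gamma\hat B$. Let $g\sim\mathcal N(0,I_L)$ be independent, and for $\tau\in[0,1]$ put
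$$w_\tau=\sqrt\tau Ax+\sqrt{\gamma(1-\tau)}\,\hat B^{1/2}g+z_1.$$
Then $w_1+z_2=y$. Given $\mathcal D$, the vector $y^\circ=w_0+z_2$ has law $\mathcal N(0,I_L+\gamma\hat B)$.

Let $F$ be 1-Lipschitz, possibly depending on $\mathcal D$, and put $\tilde F(w)=\mathbb E_{z_2}F(w+z_2)$. Since $\nabla^2\tilde F(w)=2\,\mathbb E_{z_2}[\nabla F(w+z_2)z_2^{\mathsf T}]$, Bessel's inequality gives $\|\nabla^2\tilde F\|_F^2\le2$. Gaussian integration by parts yields
$$\frac d{d\tau}\mathbb E\tilde F(w_\tau)=\frac\gamma2\,\mathbb E\operatorname{tr}\big[\nabla^2\tilde F(w_\tau)\big(\mathbb E[B|\mathcal D,w_\tau]-\hat B\big)\big].\tag{9}$$

Conditioning on $g$ and using (12), we have $I(B;w_\tau|\mathcal D)\le\gamma L$. Let $e(\gamma)=n\,\mathbb E\|B-\hat B\|_F^2$. This is nonincreasing in $\gamma$ and at most $Cn^2$. An independent observation of $B$ at SNR $\delta$ combines with $Y$ into an observation at SNR $\gamma+\delta$. Lemma 2 thus gives
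$$n\,\mathbb E\|\mathbb E[B|\mathcal D,w_\tau]-\hat B\|_F^2\le e(\gamma)-e(\gamma+\delta)+4\gamma L/\delta=:n\,\omega(\gamma).$$
For $\delta=n^{-1/2}$, we have $\int_\Gamma\omega\le Cn^{1/2}$.

By (9), $|\mathbb EF(y)-\mathbb EF(y^\circ)|\le C\omega(\gamma)^{1/2}$. Both parts of Lemma 3 then give
$$h(y^\circ|\mathcal D)-h(y|\mathcal D)\le Cn^{5/6}\omega(\gamma)^{1/6}.$$
Integrate over $\Gamma$ and apply Hölder's inequality. ∎

### B. Proof of Proposition 2

Put $b=\lfloor sn\rfloor$.

*Step 1: the rows of law $P$ remain hidden.* Let $U$ be the side observation $U_\varepsilon$ of these rows only. Let $J(t,j)=I(Y;U)$, where $Y$ is the observation at SNR $\gamma=1/t$ with $j$ Gaussian rows appended. The function $J$ is nonincreasing in $t$ and at most $\varepsilon Nn/2$.

Write $\hat B_0=\mathbb E[B|Y]$ and $\hat B=\mathbb E[B|Y,U]$. We have $J=I(B;Y)-I(B;Y|U)$, so the I-MMSE relation gives
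$$-\partial_tJ(t,j)=\frac{\gamma^2n}4\,\mathbb E\|\hat B-\hat B_0\|_F^2.$$
On nonnegative definite matrices, the Hessian of $S\mapsto\log\det(I+\gamma S)$ is bounded by $\gamma^2$ in Frobenius norm. Also $\mathbb E[\hat B|Y]=\hat B_0$. Hence
$$\tfrac12\mathbb E\log\det(I+\gamma\hat B_0)-\tfrac12\mathbb E\log\det(I+\gamma\hat B)\le-\tfrac1n\partial_tJ(t,j).$$

Appending a Gaussian row increases $J$ by at most $h(y|Y)-h(y|Y,U)+C$, where $C$ accounts for the new diagonal entry. Bound $h(y|Y)$ above by the Gaussian entropy with the same covariance, and bound $h(y|Y,U)$ below by Proposition 1. We obtain
$$J(t,j+1)\le J(t,j)-\tfrac1n\partial_tJ(t,j)+\epsilon_j(t),$$
where $\epsilon_j\ge0$ has integral $O(n^{11/12})$ on compact intervals, uniformly in $j$.

Let $\phi$ be a smooth probability density supported in $[0,\,1/\gamma-1/\gamma'-s]$, where $\gamma$ is again the SNR of the statement. Put $t_j=1/\gamma'+j/n$ and $\bar J_j=\int\phi(t-t_j)J(t,j)\,dt$. Taylor's formula gives
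$$(\phi+\phi'/n)(t-t_{j+1})=\phi(t-t_j)+O(n^{-2}).$$
Integration by parts therefore yields $\bar J_{j+1}\le\bar J_j+Cn^{11/12}$. Summing over $j<b$ and using monotonicity in $t$, we get
$$J(1/\gamma,b)\le J(1/\gamma',0)+o(n^2).\tag{10}$$

Let $q(\varepsilon)=n^{-2}\mathbb E\|\mathbb E[X|Y,U]\|_F^2$ in either of these two models. Applying the I-MMSE relation in $\varepsilon$ to $J=I(X;U)-I(X;U|Y)$, and using (14), we find
$$\tfrac\varepsilon4q(\varepsilon/2)-C\varepsilon^2\le J/n^2\le\tfrac\varepsilon2q(\varepsilon).$$
So the rows of law $P$ are hidden exactly when $\limsup_nJ/n^2=o(\varepsilon)$. By (10), this property passes from the original model to the augmented one.

From now on, $U=U_\varepsilon$ observes all the rows of $X^+$. Write $q_n^+=q_n^P+q_n^G$ for the overlap, split between the two kinds of rows. Since $I(X^+;U)\le C\varepsilon n^2$, Lemma 2 gives $q_n^P(\varepsilon)\le q(\delta)+C\varepsilon/\delta$ for every $\delta>0$. Therefore $\lim_{\varepsilon\downarrow0}\limsup_nq_n^P(\varepsilon)=0$.

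*Step 2: the Gaussian rows are hidden.* Let $x$ be a Gaussian row of $X^+$, with index $i$. Its observations are the vector $y=Ax+z$, where $A$ is formed from the other rows, the entry $Y_{ii}$, and the row $\sqrt\varepsilon x+z'$ of $U$. Integration by parts in the posterior gives
$$\hat x:=\mathbb E[x|Y,U]=\mathbb E\big[A^{\mathsf T}z+\sqrt\varepsilon z'+\sqrt{\gamma/n}\,Z_{ii}x\,\big|\,Y,U\big].$$
Consequently,
$$\mathbb E|\hat x|^2\le\mathbb E[z\cdot A\hat x]+(\sqrt{\varepsilon n}+\sqrt{2\gamma})(\mathbb E|\hat x|^2)^{1/2}.$$

Put $w=Ax+z_1$. Let $\mathcal W$ consist of $w$, $U$, and the entries of $Y$ other than those of $y$. Then $\hat x$ is a function of $(\mathcal W,z_2)$, and $z_2$ is independent of $(\mathcal W,A)$. By the symmetry between $z_1$ and $z_2$, and by Bessel's inequality,
$$\mathbb E[z\cdot A\hat x]=2\,\mathbb E\operatorname{tr}\big(\mathbb E[A|\mathcal W]^{\mathsf T}\,\mathbb E[z_2\hat x^{\mathsf T}|\mathcal W]\big)\le\sqrt2\,\big(\mathbb E\|\mathbb E[A|\mathcal W]\|_F^2\big)^{1/2}(\mathbb E|\hat x|^2)^{1/2}.$$
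Thus $\mathbb E|\hat x|^2\le4\,\mathbb E\|\mathbb E[A|\mathcal W]\|_F^2+4\varepsilon n+8\gamma$.

Given $Y$, knowing $w$ amounts to knowing $Ax+z_1-z_2$, whose noise is independent of $(X^+,Y,U)$. So $I(X^+;w|Y,U)\le Cn$ by (12). Lemma 2 then gives
$$\mathbb E\|\mathbb E[A|\mathcal W]\|_F^2\le\gamma n\,q_n^+(2\varepsilon)+C/\varepsilon.$$
Summing over the $b$ Gaussian rows, we get
$$q_n^G(\varepsilon)\le4\gamma s\,q_n^+(2\varepsilon)+4s\varepsilon+o(1).$$
Together with Step 1, this shows that $\bar q=\lim_{\varepsilon\downarrow0}\limsup_nq_n^+(\varepsilon)$ satisfies $\bar q\le4\gamma s\,\bar q$. Hence $\bar q=0$. ∎

### C. Proof of Proposition 3

Both $P$ and $\mathcal N(0,1)$ can be approximated in $W_2$, within any $\eta>0$, by bounded laws of mean $0$ and variance $1$. Such an approximation changes (4) by at most $\gamma L\eta^2$ in mean square. It therefore suffices to compare two fixed bounded laws $P_0,P_1$ of mean $0$ and variance $1$.

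Put $\Delta=P_1-P_0$. This signed measure annihilates polynomials of degree at most two. Let $x$ have i.i.d. entries of law $P_0+\tau\Delta$, and put $w=Ax+z_1$. Write $a_k$ for the columns of $A$.

Let $F$ be 1-Lipschitz, possibly depending on $Y$. Shifting $z_2$ by a vector $v$ multiplies its density by $\ell(v)=\exp(2v\cdot z_2-|v|^2)$. Hence
$$\frac d{d\tau}\mathbb EF(w+z_2)=\mathbb E[F(w+z_2)\Lambda],\qquad\Lambda=\sum_{k=1}^n\int\ell\big((\xi-x_k)a_k\big)\Delta(d\xi).$$
The average of $\Lambda$ over $z_2$ is zero. By the Gaussian Poincaré inequality in $z_2$, the square of the derivative is at most $\frac12\mathbb E\bar\Lambda^2$, where $\bar\Lambda=\mathbb E[\Lambda|Y,w,z_2]$.

Let $(X',x')$ be a conditionally independent copy of $(X,x)$ given $(Y,w)$, and put $Q=X^{\mathsf T}X'/n$. Since $\mathbb E_{z_2}\ell(v)\ell(v')=e^{2v\cdot v'}$,
$$\mathbb E\bar\Lambda^2=\mathbb E\sum_{k,l}\iint e^{2\gamma(\xi-x_k)(\xi'-x_l')Q_{kl}}\,\Delta(d\xi)\Delta(d\xi').$$
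The terms of order $0$, $1$ and $2$ in $Q_{kl}$ vanish. With $\Theta=\sum_k\max_l|Q_{kl}|$, it follows that
$$\mathbb E\bar\Lambda^2\le C\,\mathbb E\sum_{k,l}|Q_{kl}|^3e^{C|Q_{kl}|}\le C\,\mathbb E\big[\Theta\|Q\|^2e^{C\|Q\|}\big]\le C(n\,\mathbb E\Theta)^{1/2}.\tag{11}$$
The last step uses Cauchy–Schwarz, the bound $\Theta\le n\|Q\|$, and Lemma 1.

It remains to show that $\mathbb E\Theta=o(n)$. For each $k$, record a maximising index $l$ and the sign of $Q_{kl}$. Let $V$ consist of these records together with $w$ and $X'$. Let $Y^+$ be the observation of $X^+$. Since $X'$ is generated from $(Y,w)$ by independent randomness, (12) gives
$$I(X^+;V|Y^+)\le\gamma L+n\log(2n).$$
Moreover, $\Theta=\frac1n\operatorname{tr}(X^{\mathsf T}\hat X)$, where the columns of $\hat X$ are signed columns of $X'$ determined by $V$. We have $\mathbb E\|\hat X\|_F^2\le n\,\mathbb E\|X'\|^2\le Cn^2$. Applying (13) to $X^+$ and using Cauchy–Schwarz gives $\mathbb E\Theta=o(n)$, uniformly in $\tau$ and in the choice of rows.

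By (11), the derivative in $\tau$ is $o(\sqrt n)$, uniformly in $F$. Part 2 of Lemma 3 completes the proof. ∎

## Appendix D: Proof of Proposition 4

*Part 1.* Integrating (14) gives $I_P(t)\ge t/2-t^2\mathbb E\xi^4/4$. So $q=0$ is optimal in (5) whenever $\lambda\le1/\mathbb E\xi^4$, which proves the second inequality.

Now let $\lambda=\gamma c<\lambda_\star$, and choose $\delta>0$ with $i_P(\lambda+\delta)=(\lambda+\delta)/4$. Revealing all columns of $X$ but one leaves the rank-one model of (5), at SNR at most $\lambda$. Hence $q_n(\varepsilon)\le c\,\mathbb EQ_\varepsilon$. Here $Q_\varepsilon=u\cdot u'/N$, and $u'$ is a posterior sample in the rank-one model with SNR $\lambda$ and side information $\varepsilon$.

Let $i_N(\lambda,\varepsilon)$ be the mutual information of that model divided by $N$. Then
$$\partial_\lambda i_N=\tfrac14(1-\mathbb EQ_\varepsilon^2)+O(1/N),\qquad\partial_\varepsilon i_N=\tfrac12(1-\mathbb EQ_\varepsilon).$$
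We use the standard Guerra interpolation along the segment from $(\lambda,\varepsilon)$ to $(\lambda+\delta,0)$. Completing the square gives
$$i_N(\lambda+\delta,0)\le i_N(\lambda,\varepsilon)+\frac\delta4-\frac\varepsilon2+\frac{\varepsilon^2}{4\delta}+o(1).$$
The left side tends to $(\lambda+\delta)/4$, while $i_N(\lambda,0)\le\lambda/4+o(1)$. Therefore $\limsup_N\int_0^\varepsilon\mathbb EQ_t\,dt\le\varepsilon^2/(2\delta)$. Since $\mathbb EQ_t$ is nondecreasing in $t$, the factor is hidden.

*Part 2.* We have $\limsup_n\mathcal I_N\le H(P)/c$. By Theorem 1, it suffices to show that $\mathcal I^\circ\to\infty$ as $\gamma\to\infty$.

For Gaussian entries, $Y$ and $\bar Y$ have the same law, so $\mathcal I_N\to\mathcal I^\circ$ by Lemma 6. Condition on half of the rows, and retain only their products with the other half. This gives
$$\mathcal I^\circ\ge\frac18\int\log(1+\gamma x)\,dF_{c/2}(x),$$
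where $F_{c/2}$ is the Marčenko–Pastur law of ratio $c/2$. The right side diverges.

*Part 3.* Fix $\lambda\ne1$, put $\gamma=\lambda/c$, and let $c\to\infty$. At a point $x$ with $\rho(x)>0$, the imaginary and real parts of (2) give
$$d:=\frac\gamma{|1+\sqrt\lambda m|^2}=\frac1{|m|^2}-1,\qquad f(x)=-d\,\big(2\Re m+\sqrt\lambda|m|^2\big).$$
Where $|1+\sqrt\lambda m|\ge\gamma^{1/8}$, we have $f^2/\gamma\le C\gamma^{1/2}$.

Elsewhere, $m=-\lambda^{-1/2}+o(1)$. This is impossible if $\lambda<1$, since $|m|\le1$. If $\lambda>1$, it forces
$$f(x)=\frac{\lambda-1}{\sqrt\lambda}+o(1),\qquad x=\sqrt\lambda+\frac1{\sqrt\lambda}+o(1)>2.$$
Because $B$ has rank at most $n$, we have $\mu((2,\infty))\le1/c$. By (3),
$$\liminf_{c\to\infty}\mathcal E^\circ\ge1-\big((1-1/\lambda)^+\big)^2=4\,i_G'(\lambda),$$
where $i_G$ is (5) for Gaussian entries. Fatou's lemma gives $\liminf_{c\to\infty}c\,\mathcal I^\circ\ge i_G(\lambda)$ for every $\lambda$.

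On the other hand, independence of the columns gives $I(X;Y)\le\sum_kI(u_k;Y|(u_l)_{l\ne k})$. So $\limsup_nc\,\mathcal I_N\le i_P(\lambda)$.

If $\lambda>\lambda_\star$, then $i_P(\lambda)<i_G(\lambda)$. For $\lambda\le1$, this holds because $i_G(\lambda)=\lambda/4$. For $\lambda>1$, take $q=1-1/\lambda$ in (5) and use $I_P(t)<\frac12\log(1+t)$. Thus $\mathcal I_N\not\to\mathcal I^\circ$ for large $c$, and Theorem 1 gives $c\gamma_\star(c)\le\lambda$. ∎

## Appendix E: Useful Lemmas

If $z\sim\mathcal N(0,\sigma^2I)$ is independent of $(\zeta,v,\mathcal D)$, we have the standard bound
$$I(\zeta;v+z|\mathcal D)\le\mathbb E|v|^2/(2\sigma^2).\tag{12}$$

**Lemma 1** ([20, Section 4.4]). *In a mixed model, $\mathbb P(\|X\|>C\sqrt n+t)\le2e^{-\kappa t^2}$, and the same holds for $Z$. In particular, for each fixed $K$, $\mathbb E\exp(K\|X\|^2/n)$ is bounded for large $n$.*

**Lemma 2.** *Let $\zeta$ be a square-integrable random vector. Let $G_\delta=\sqrt\delta\,\zeta+g$, where $g$ is standard Gaussian and independent of $(\zeta,\mathcal D,V)$. Then*
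$$\mathbb E|\mathbb E[\zeta|\mathcal D,V]|^2\le\mathbb E|\mathbb E[\zeta|\mathcal D,G_\delta]|^2+\frac2\delta I(\zeta;V|\mathcal D).$$
*For symmetric matrices observed in the noise $Z$, the constant $2$ becomes $4$.*

*Proof:* We have
$$I(\zeta;G_\delta|\mathcal D)-I(\zeta;G_\delta|\mathcal D,V)=I(V;G_\delta|\mathcal D)\le I(\zeta;V|\mathcal D).$$
By the I-MMSE relation, the left side equals
$$\frac12\int_0^\delta\big[\operatorname{mmse}(\zeta|\mathcal D,G_t)-\operatorname{mmse}(\zeta|\mathcal D,V,G_t)\big]dt.$$
The integrand is at least $\operatorname{mmse}(\zeta|\mathcal D,G_\delta)-\operatorname{mmse}(\zeta|\mathcal D,V)$, which proves the inequality. For matrices, note that $Z$ has variance $2$ in every Frobenius-orthonormal coordinate. ∎

In particular, for a hidden factor,
$$I(X;V|Y)\le n^{3/2}\quad\Longrightarrow\quad\mathbb E\|\mathbb E[X|Y,V]\|_F^2=o(n^2),\tag{13}$$
uniformly in $V$.

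We also use a scalar bound. The derivative of the scalar MMSE is minus the mean squared posterior variance [16], so it is at least $-\mathbb E\xi^4$. Hence
$$\mathbb E\big(\mathbb E[\xi|\sqrt t\,\xi+g]\big)^2\le t\,\mathbb E\xi^4.\tag{14}$$

**Lemma 3.**

1. *Let $y=v+z$, where $z\sim\mathcal N(0,\sigma^2I)$ is independent of $(v,\mathcal D)$ and $\sigma^2\ge1$. If $\mathbb E|y|^2,\mathbb E|y'|^2\le K^2$, then, for every coupling given $\mathcal D$,*
$$h(y'|\mathcal D)-h(y|\mathcal D)\le CK(\mathbb E|y-y'|^2)^{1/2}.$$
2. *Suppose that $\mathbb E|y|^4,\mathbb E|y'|^4\le Cn^2$. Suppose also that $|\mathbb EF(y)-\mathbb EF(y')|\le\eta$ for all 1-Lipschitz $F$ depending measurably on $\mathcal D$. Then some coupling given $\mathcal D$ satisfies $\mathbb E|y-y'|^2\le C(\eta n)^{2/3}$.*

*Proof:* Part 1 is [21, Propositions 1 and 2], applied conditionally on $\mathcal D$ and followed by Cauchy–Schwarz. For part 2, Kantorovich duality gives a coupling with $\mathbb E|y-y'|\le\eta$. Hölder's inequality then interpolates between the first and fourth moments. ∎

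**Lemma 4** ([22, Chapter 5]). *For $d\ge3$, Haar measure on $SO(d)$ satisfies $\operatorname{Ent}(F)\le\frac Cd\,\mathbb E[|\nabla F|^2/F]$ for smooth positive $F$. If $F$ is centred and $K$-Lipschitz for the Frobenius norm, then $\log\mathbb Ee^F\le CK^2/d$.*

**Lemma 5.** *Let $\nu$ be the image under a $C$-Lipschitz map of a product of $d$ uniformly sub-Gaussian laws. For any $\nu'$, with $H=D(\nu'\|\nu)$, we have $W_2(\nu',\nu)^2\le C(H+\sqrt{dH})$.*

*Proof:* Lift $\nu'$ to the product space with the same density, and hence the same divergence. For one coordinate, the inequality is [23, Corollary 2.3]. Marton's sequential coupling [24], the chain rule for relative entropy and Cauchy–Schwarz extend it to $d$ coordinates. ∎

**Lemma 6.** *For every $P$, $\gamma$ and $c$,*
$$D(Y\|\bar Y)=h(\bar Y)-h(Y)=N^2(\mathcal I^\circ-\mathcal I_N)+o(n^2).$$

*Proof:* The first equality holds because the density of $\bar Y$ is the rotation average of that of $Y$. Since $N^2\mathcal I_N=h(Y)-h(Z)$, it remains to compute $h(\bar Y)-h(Z)$. Write $\Sigma(\mu)=\iint\log|x-y|\,d\mu(x)d\mu(y)$.

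By Weyl's integration formula, an orthogonally invariant matrix with ordered eigenvalues $\sqrt N\ell_1,\dots,\sqrt N\ell_N$ has entropy
$$h(\ell)+\mathbb E\sum_{i<j}\log|\ell_i-\ell_j|+c_N,$$
where $c_N$ depends only on $N$.

For $\bar Y$, the second moment bound gives $h(\ell)\le CN$. By Lemma 1, the empirical law of the $\ell_i$ converges to $\mu$ in $W_2$, in mean square. Truncating the logarithm from below, we obtain
$$h(\bar Y)\le c_N+\tfrac{N^2}2\Sigma(\mu)+o(n^2).$$

Now let $Y^*$ be orthogonally invariant, with the $\ell_i$ obtained by ordering i.i.d. samples of $\mu$. Then $h(Y^*)=c_N+\frac{N^2}2\Sigma(\mu)+O(N\log N)$. Coupling $Y^*$ and $\bar Y$ through common eigenvectors gives $W_2(Y^*,\bar Y)=o(n)$. The matrix $\bar Y$ is an independent sum of a signal and a copy of $Z$, so Lemma 3 gives $h(Y^*)\le h(\bar Y)+o(n^2)$. Therefore
$$h(\bar Y)=c_N+\tfrac{N^2}2\Sigma(\mu)+o(n^2).$$
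At $\gamma=0$, the law $\mu$ is the semicircle law and $\Sigma(\mu)=-1/4$. Subtracting this case gives $h(\bar Y)-h(Z)=N^2\mathcal I^\circ+o(n^2)$. ∎
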